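\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\ms}{\mu_\star}
\newcommand{\Ss}{\varSigma_\star}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator*{\argmin}{argmin}

\begin{document}
\title{Robust Mean Estimation with Gaussian Constants\\
in Banach and Hilbert Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study whether the Gaussian concentration inequality for the sample mean,
with its exact constants, can be reproduced for heavy-tailed data. In every
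separable Banach space, a reweighted sample mean that requires no knowledge of
the distribution attains the optimal constant $\sqrt2$ in the deviation term,
together with an absolute multiple of the complexity term. It is
shift-equivariant and tolerates adversarial contamination. In Hilbert spaces,
given bounds on the trace and the norm of the covariance, a second estimator
attains both Gaussian constants up to a factor $1+o(1)$, with no restriction on
the dimension. We also prove that in general Banach spaces no estimator can
attain both constants.
\end{abstract}

\section{Introduction}
Let $X,X_1,\dotsc,X_n$ be i.i.d.\ with law $\mathcal P$ in a separable real
Banach space $(\mathbb B,\norm\cdot)$, whose dual is
$(\mathbb B^*,\norm\cdot_*)$. We assume that $\E\norm X<\infty$ and that the
covariance operator $\Ss$ is bounded, and we write
\[
\ms=\E X,\qquad
\sigma^2=\norm{\Ss}_{\mathrm{op}}=\sup_{\norm u_*\le1}\var u(X),\qquad
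R_n=\E\Bigl\lVert\frac1n\sum_{i=1}^nX_i-\ms\Bigr\rVert .
\]
For Gaussian $X$, the sample mean $\hat\mu$ obeys
\begin{equation}\label{eq:gauss}
\norm{\hat\mu-\ms}\le R_n+\sigma\sqrt{\frac{2\log(1/\delta)}n}
\end{equation}
with probability at least $1-\delta$. By symmetrization, $\sqrt n R_n$ is within
a factor of two of the Rademacher complexity
\[
C_n=\frac1{\sqrt n}\,\E\Bigl\lVert\sum_{i=1}^n\varepsilon_i(X_i-\ms)\Bigr\rVert,
\]
where the $\varepsilon_i$ are independent uniform signs. Throughout, $C$
denotes an absolute constant whose value may change, and $c_0>0$ is a
sufficiently small absolute constant.

Bahmani \cite[Theorem 1]{Bah} used the empirical characteristic function to
reproduce \eqref{eq:gauss} for heavy-tailed data up to constants and a
mean-dependent term. His accuracy level is
\begin{equation}\label{eq:bah}
\max\Biggl\{\frac{96C_n+12\sigma\sqrt{\log(1/\delta)}}{\sqrt n},\
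9\Bigl(\frac{\log(1/\delta)}n\Bigr)^{2/3}\norm\ms\Biggr\}.
\end{equation}
The mean-dependent term is known to be avoidable \cite{DL}. The question here is
whether the constants can be made exact: can \eqref{eq:gauss} itself be attained,
up to a factor $1+o(1)$, as $\delta\to0$ and $\log(1/\delta)/n\to0$? Positive
answers are known on the line \cite{Cat,LV1}, and in Euclidean spaces whose
dimension is much smaller than $\log(1/\delta)$ \cite{LMVW,Rub} or whose
effective dimension is much larger than $\log^2(1/\delta)$ \cite{LV2}.

We show that the deviation term of \eqref{eq:gauss} is attainable for every norm
(Theorem~\ref{thm:banach}), that the whole inequality is attainable in every
Hilbert space when covariance bounds are supplied (Theorem~\ref{thm:hilbert}),
and that the whole inequality is unattainable for some norms
(Theorem~\ref{thm:lower}). Estimating each functional $u(\ms)$ separately and
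then reconciling the estimates loses a constant factor. Both of our estimators
avoid this loss by giving each sample one weight, shared by all directions.

\section{The Mean Estimators and Their Properties}
Put $K=\log(2/\delta)$. We start from a median-of-means pilot. Let $k$ be an odd
integer in $[16K,16K+2]$, and let $Y_1,\dotsc,Y_k$ be the averages of disjoint
blocks of $\lfloor n/k\rfloor$ samples. The pilot $\mu_0$ is any point at which
\begin{equation}\label{eq:pilot}
z\mapsto\sup_{\norm u_*\le1}\bigl|u(z)-\med_ju(Y_j)\bigr|
\end{equation}
is at most twice its infimum. Next define
\[
\psi(w)=w-1-\log w,\qquad
q(y)=\begin{cases}y^2,&|y|\le H,\\2H|y|-H^2,&|y|>H,\end{cases}
\]
where $H$ is the absolute constant in Lemma~\ref{lem:scalar} below. For
$\lambda\ge0$ let
\begin{equation}\label{eq:weights}
w(\lambda)=\argmin_{w\in(0,\infty)^n}\ \sum_{i=1}^n\psi(w_i)
+\sup_{\norm v_*\le\lambda}\sum_{i=1}^nw_i\,q\bigl(v(X_i-\mu_0)\bigr).
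\end{equation}
The objective is strictly convex and coercive, so $w(\lambda)$ is unique and
continuous in $\lambda$. Also $w(0)=(1,\dotsc,1)$. Take the smallest $\lambda$
for which $\sum_i(1-w_i(\lambda))=K/3$, and set
\begin{equation}\label{eq:est}
\hat\mu=\mu_0+\frac1n\sum_{i=1}^nw_i(\lambda)(X_i-\mu_0).
\end{equation}
If no such $\lambda$ exists, set $\hat\mu=\mu_0$. The only inputs are the sample
and $\delta$. If $\mu_0-X_1$ is selected as a function of the differences
$X_i-X_1$, then $\hat\mu$ is shift-equivariant.

\begin{thm}\label{thm:banach}
Let $\delta\in(0,1)$ and $K=\log(2/\delta)\le c_0n$. With probability at least
$1-\delta$,
\begin{equation}\label{eq:main}
\norm{\hat\mu-\ms}\le\frac{C\,C_n}{\sqrt n}
+\Bigl(1+\frac{CK}n+\frac C{\sqrt n}\Bigr)\,\sigma\sqrt{\frac{2K}n}.
\end{equation}
\end{thm}

Thus the constant $12$ in \eqref{eq:bah} becomes $\sqrt2$, which is optimal even
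for Gaussian data on the line \cite{Cat}. In a Hilbert space
$C_n\le\sqrt{\tr\Ss}$, so the error is $(1+o(1))\sigma\sqrt{2K/n}$ whenever
$K=o(n)$ and the \emph{effective} dimension $\tr\Ss/\sigma^2$ is $o(K)$. The
ambient dimension may be infinite.

\subsection{Both constants in Hilbert spaces}
In a Hilbert space, \eqref{eq:gauss} is customarily written with
$\sqrt{\tr\Ss/n}$ in place of $R_n$. This form is attainable for every relative
size of its two terms.

\begin{thm}\label{thm:hilbert}
Let $\mathbb B$ be a separable Hilbert space, let $T,V>0$, and let
$\delta\in(0,1)$ satisfy $K=\log(3/\delta)\le c_0n$. There is a randomized
estimator $\tilde\mu$, depending on $T,V,\delta$, such that for every law with
$\tr\Ss\le T$ and $\sigma^2\le V$, with probability at least $1-\delta$,
\[
\norm{\tilde\mu-\ms}\le\Bigl(1+C\Bigl(\frac Kn\Bigr)^{1/3}\Bigr)
\Biggl(\sqrt{\frac Tn}+\sqrt{\frac{2VK}n}\Biggr).
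\]
\end{thm}

The estimator shrinks each centered sample according to its norm. It then
accepts the samples one at a time, with probabilities that keep their empirical
covariance below a barrier. The construction is given in
Section~\ref{sec:hilbert}.

Two matters are not settled by Theorem~\ref{thm:hilbert}. We do not know whether
the knowledge of $T$ and $V$ can be dispensed with. Also, when its two terms are
comparable, \eqref{eq:gauss} is not the exact Gaussian quantile, and we do not
determine the exact minimax radius in that regime.

\subsection{Both constants cannot be attained for general norms}
One would like to replace the first term of \eqref{eq:main} by $(1+o(1))R_n$.
This is impossible, even when bounds on $R_n$ and $\sigma$ are supplied.

\begin{thm}\label{thm:lower}
For every sufficiently small $\delta$ and every $n\ge200\log(1/\delta)$, there
are a dimension $d$ and numbers $\bar R,\bar\sigma>0$ with the following
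property. For every estimator $\hat\mu$, possibly randomized, some law on
$\ell_\infty^d$ with $R_n\le\bar R$ and $\sigma\le\bar\sigma$ satisfies
\[
\P\Biggl(\norm{\hat\mu-\ms}_\infty>1.01\Bigl(\bar R
+\bar\sigma\sqrt{\tfrac{2\log(1/\delta)}n}\Bigr)\Biggr)>\delta .
\]
\end{thm}

\subsection{Robustness in adversarial settings}
The estimator \eqref{eq:est} also withstands strong contamination. Unlike
\cite[Corollary 2]{Bah}, the guarantee does not depend on $\norm\ms$.

\begin{cor}\label{cor:adv}
There is an absolute constant $C'$ for which the following holds. Suppose that
an adversary inspects the sample and replaces at most $\eta n$ of its points.
Compute \eqref{eq:est} from the altered sample with $K=\log(2/\delta)+C'\eta n$.
If $K\le c_0n$, then \eqref{eq:main} holds for this $K$ with probability at least
$1-\delta$.
\end{cor}

\subsection{Related work}
For general norms, bounds of the order \eqref{eq:gauss} and close variants
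appear in \cite{LM,Bah,DL}, with non-sharp constants. The complexity term can be
reduced under additional assumptions \cite{BM} or for $\ell_p$ norms \cite{ACH}.
Those results are also up to constant factors, and are complementary to ours.

On the line, Catoni \cite{Cat} attained $\sqrt2$ with known variance. Lee and
Valiant \cite{LV1} did so with unknown variance; the rule of discarding a total
weight of about $\frac13\log(1/\delta)$ is theirs. In Euclidean $\mathbb R^d$,
combining the directional bounds of Catoni and Giulini \cite{CG} loses Jung's
factor $\sqrt{2d/(d+1)}$. Gupta, Hopkins and Price \cite{GHP} reduced this factor
and asked whether the Gaussian bound can be matched up to $1+o(1)$.
Theorem~\ref{thm:hilbert} answers this in their setting of a known covariance
bound, for all $d$. Lee and Valiant \cite{LV2} had attained the trace term,
without knowledge of $\Ss$, for effective dimension $\omega(K^2)$.

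The closest results to Theorem~\ref{thm:banach} are Euclidean. Rubtsov
\cite{Rub} attains $\sqrt2$ with unknown $\sigma$ when $d=o(K)$, building on a
draft of Lee, Mathashery, Valiant and Wang \cite{LMVW} which, as reported in
\cite{Rub}, covers $d^2\log K=o(K)$. Both fit weights by a convex program
involving the top eigenvalue of the weighted covariance, and \eqref{eq:weights}
is a program of the same kind. Their analyses use nets or Gaussian averaging in
$\mathbb R^d$, and a computer-assisted scalar inequality. Here the Lipschitz
function $q$ and Proposition~\ref{prop:wills} remove both the dimension and the
Euclidean structure, and the penalty $\psi$ leads to a scalar inequality that can
be proved by hand. On the other hand, \cite{Rub} has a smaller second-order term
for nearly isotropic laws and gives efficient algorithms, which we do not pursue.

Proposition~\ref{prop:wills} is an empirical counterpart of the Gaussian bound on
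the Wills functional \cite{Vit}; see \cite{GM} for related estimates. The proof of
Theorem~\ref{thm:hilbert} draws on spectral barriers \cite{BSS} and on the method
of mixtures for self-normalized sums \cite{PLS}.

\section{Proofs}
Each theorem is proved first, and the auxiliary statements afterwards. We omit
routine questions of measurability. We use symmetrization and the contraction
principle \cite{LT}: composing a class with an $L$-Lipschitz function multiplies
$\E\sup_f\sum_i\varepsilon_if(X_i)$ by at most $L$.

\subsection{Proof of Theorem \ref{thm:banach} and Corollary \ref{cor:adv}}
We prove the corollary, of which the theorem is the case $\eta=0$. Three
ingredients are needed. The first is standard; compare \cite{LM,DL}.

\begin{lem}\label{lem:pilot}
If $\log2\le K\le n/40$ and at most $K$ samples are altered, then
$\norm{\mu_0-\ms}\le C(C_n+\sigma\sqrt K)/\sqrt n$ with probability at least
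$1-e^{-K}$.
\end{lem}

The second makes Chernoff's bound uniform over a class without any loss in the
constant.

\begin{prop}\label{prop:wills}
For a class $\mathcal F$ of functions bounded by $b$ in absolute value, let
\[
W=\sup_{f\in\mathcal F}\Bigl[\sum_{i=1}^nf(X_i)-n\log\E e^{f(X)}\Bigr].
\]
Then $\log\E e^W\le2e^{2b}\,\E\sup_{f\in\mathcal F}\sum_i\varepsilon_if(X_i)$.
\end{prop}

The third provides the adaptation to $\sigma$. Its parameter $G$ will measure the
mismatch between the fitted scale and the true one.

\begin{lem}\label{lem:scalar}
There are absolute constants $H\ge4$ and $M\ge e^5$ with the following property.
For every $G\ge e^{-4}$ there are $a\in[1/M,M]$, $A,B\in[0,M]$, $c\ge0$ and
$d\in\mathbb R$ such that
\begin{equation}\label{eq:budget}
3+A+BG+c-d\le a\sqrt6,
\end{equation}
and, for all $z\in\mathbb R$ and $t\ge0$, the number $F=1+az+Aq(z)+Bt$ satisfies
$F\ge1/M$ and
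\begin{equation}\label{eq:scalar}
\frac{az-c\,q(\sqrt G z)+dt}{1+t}\le\log\min\{F,M\}.
\end{equation}
If $G\ge400$, then moreover $B=0$ and $d\le0$.
\end{lem}

\paragraph{The good event.}
Let $s=\max\{\sigma,M'C_n/\sqrt K\}$, where $M'\ge1$ is an absolute constant
chosen below. (If $s=0$, use any $s>0$ and let it tend to zero.) Put $J=K/3$ and
$\lambda_0=\sqrt{J/n}/s$. By Lemma~\ref{lem:pilot}, with probability at least
$1-\delta/2$,
\[
\norm{\mu_0-\ms}\le\Delta:=Cs\sqrt{K/n}.
\]
Let $\mathcal L$ consist of the functions $x\mapsto v(x-z)$ with
$\norm v_*\le M\lambda_0$ and $\norm{z-\ms}\le\Delta$. Let $\mathcal G$ consist of
the finite sums
\[
g=\ell_0+\sum_{j\ge1}\alpha_j\,q\circ\ell_j,\qquad
\ell_j\in\mathcal L,\quad\alpha_j\ge0,\quad\sum_j\alpha_j\le2M,
\]
for which $1+g\ge1/M$ everywhere. The functions $f_g=\log\min\{1+g,M\}$ satisfy
$|f_g|\le\log M$ and $\log\E e^{f_g(X)}\le\E g(X)$. Now $f_g$ is an $M$-Lipschitz
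function of $g$, the function $q$ is $2H$-Lipschitz, and passing to a convex hull
does not change a Rademacher supremum. Hence
\[
\E\sup_{g\in\mathcal G}\sum_i\varepsilon_if_g(X_i)
\le C\,\E\sup_{\ell\in\mathcal L}\sum_i\varepsilon_i\ell(X_i)
\le C\lambda_0\sqrt n\,(C_n+\Delta).
\]
The adversary changes $\sum_if_g(X_i)$ by at most $2\eta n\log M$, so we take
$C'=2\log M$. From now on $X_i$ denotes the observed sample. By
Proposition~\ref{prop:wills} and Markov's inequality, with probability at least
$1-\delta/2$,
\begin{equation}\label{eq:event}
\sum_if_g(X_i)\le n\!\int\! g\,d\mathcal P+K+C\lambda_0\sqrt n\,(C_n+\Delta)
\qquad\text{for all }g\in\mathcal G.
\end{equation}
We work on the intersection of these two events. All remainders below are at
most
\[
C\bigl[\lambda_0\sqrt n\,(C_n+\Delta)+n\lambda_0^2\Delta^2\bigr]
\le\mathcal R:=CJ\Bigl(\frac{C_n}{s\sqrt K}+\frac1{\sqrt n}+\frac Kn\Bigr).
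\]
The constants so far do not depend on $M'$. We choose $M'$ large and $c_0$ small
enough that $\mathcal R<J$.

\paragraph{The weights.}
Write $Z_i=X_i-\mu_0$ and $G=(\lambda/\lambda_0)^2$. The supremum in
\eqref{eq:weights} is the support function of the compact set
$\{(q(v(Z_i)))_i:\norm v_*\le\lambda\}\subset\mathbb R^n$. By first-order
optimality, the vector $t_i=1/w_i-1$ is a convex combination of points of this set
that attain the supremum. Thus $t_i=t(X_i)$, where $t(\cdot)$ is a convex
combination of functions $q(v(\cdot-\mu_0))$ with $\norm v_*\le\lambda$, and
\begin{equation}\label{eq:kkt}
w_i=\frac1{1+t_i},\qquad
\sup_{\norm v_*\le\lambda}\sum_iw_iq(v(Z_i))=\sum_iw_it_i=\sum_i(1-w_i).
\end{equation}
Since $q(y)\le y^2$, we also have
$n\int t\,d\mathcal P\le G(J+n\lambda_0^2\Delta^2)$.

Suppose that $\sum_i(1-w_i)=J$. We first rule out $G<e^{-4}$. By concavity of the
logarithm,
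\[
\log(1+e^4t)\ge\log(1+t)+\frac{4t}{1+t}\ge\frac{5t}{1+t}.
\]
If $G<e^{-4}$, then \eqref{eq:event} with $g=e^4t(\cdot)$ would give
$5J\le J+K+\mathcal R<5J$, which is absurd.

We may therefore take the constants of Lemma~\ref{lem:scalar}. Fix $u$ with
$\norm u_*\le1$, and let $z(x)=\lambda_0u(x-\mu_0)$. The function
$g=az+A\,q\circ z+Bt$ belongs to $\mathcal G$, because either $B=0$ or
$\lambda\le20\lambda_0$. By \eqref{eq:scalar} and \eqref{eq:kkt},
\[
\sum_if_g(X_i)\ge an\lambda_0\,u(\hat\mu-\mu_0)-(c-d)J,
\]
whereas
\[
n\!\int\! g\,d\mathcal P\le an\lambda_0\,u(\ms-\mu_0)+(A+BG)(J+n\lambda_0^2\Delta^2).
\]
Substituting both into \eqref{eq:event} and using \eqref{eq:budget}, we obtain
\[
an\lambda_0\,u(\hat\mu-\ms)\le(3+A+BG+c-d)J+\mathcal R\le a\sqrt6\,J+\mathcal R.
\]
Take the supremum over $u$. Since $J/(n\lambda_0)=s\sqrt{J/n}$,
\[
\norm{\hat\mu-\ms}\le\Bigl(1+\frac C{\sqrt n}+\frac{CK}n\Bigr)s\sqrt{\frac{2K}n}
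+\frac{C\,C_n}{\sqrt n}.
\]
This implies \eqref{eq:main}, because $s\le\sigma+M'C_n/\sqrt K$.

Finally, suppose that $\sum_i(1-w_i(\lambda))<J$ for all $\lambda$. For $G\ge400$
we have $c-d\ge0$, so the same argument bounds the error of the right-hand side of
\eqref{eq:est}. By \eqref{eq:kkt}, $w_i(\lambda)Z_i\to0$ as $\lambda\to\infty$.
The bound therefore holds for $\hat\mu=\mu_0$.\qed

\subsection{Proof of Theorem \ref{thm:hilbert}}\label{sec:hilbert}
We first treat a Poisson model, in which the Gaussian inequality holds exactly.
Write $r=\norm x$. Let $\nu$ be an unknown finite measure on $\mathbb B$ with
\begin{equation}\label{eq:nu}
\int x\otimes x\,d\nu\preceq I,\qquad\int r^2\,d\nu\le D,
\end{equation}
and let $m=\int x\,d\nu$. We observe a Poisson process with intensity $\nu$. We
claim that for every $b>0$ there is a randomized estimator $S$ with
\begin{equation}\label{eq:mgf}
2\log\E\exp\Bigl(\frac{\norm{S-m}^2}{2(1+b)}\Bigr)\le\frac Db .
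\end{equation}
For $b=\sqrt{D/(2K)}$ we have $(1+b)(D/b+2K)=(\sqrt D+\sqrt{2K})^2$. Markov's
inequality then gives
\begin{equation}\label{eq:poisson}
\P\bigl(\norm{S-m}>\sqrt D+\sqrt{2K}\bigr)\le e^{-K}.
\end{equation}

\paragraph{The thinning procedure.}
Let $\varphi(y)=-\log(1-e^y)$ for $y<0$, and $\varphi(y)=\infty$ otherwise. The
procedure has parameters $\lambda,\Lambda,L,\beta>0$ with
$\zeta:=\lambda L-\Lambda>0$, and a shrinkage factor $a=a(r)\in(0,1]$. For
$t\in[0,1]$ and a finite-rank operator $A\succeq0$, put
\[
\Phi_t(A)=\tr\bigl[\varphi(\lambda A-(\zeta+\Lambda t)I)
-\varphi(-\zeta-\Lambda t)I\bigr]\ge0.
\]
Replace each point $x$ by $y=ax$, and give the points independent uniform arrival
times in $[0,1]$. Let $A_t$ be the sum of $y\otimes y$ over the points accepted
before time $t$. Accept a point $y$ arriving at time $t$ with probability
\begin{equation}\label{eq:accept}
p_t(y)=\exp\Bigl(\Phi_t(A_t)-\Phi_t(A_t+y\otimes y)-\frac{\norm y^2}{6\beta+4}\Bigr),
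\end{equation}
and let $S$ be the sum of the accepted points. Define
\[
\kappa(\beta)=\log\Bigl(1+\frac2{3\beta}\Bigr)+\frac1{3\beta+2}
=\int_0^1\frac{du}{\beta+\min\{u,2/3\}} .
\]
The integral shows that $\kappa(\beta)\le1/\beta$ and, by the Cauchy--Schwarz
inequality, that $(1/\kappa)'\ge1$.

\begin{prop}\label{prop:thin}
Assume \eqref{eq:nu}, and suppose that
\begin{equation}\label{eq:shrink}
e^{\lambda a^2r^2}-1\le\Lambda r^2\qquad\nu\text{-a.e.}
\end{equation}
Let $\theta=\beta+(2+L)/3$ and $m_a=\int ax\,d\nu$. For every $h\in\mathbb B$,
\[
2\log\E\exp\Bigl(\frac{\norm{S-m_a+h}^2}{2\theta}\Bigr)
\le\frac{\norm h^2}\beta+\int\bigl(\kappa(\beta)a^2+2\varphi(-\zeta)\bigr)r^2\,d\nu .
\]
\end{prop}

The choice $h=m_a-m$ accounts for the bias of shrinkage. By the Cauchy--Schwarz
inequality and \eqref{eq:nu}, it satisfies $\norm h^2\le\int(1-a)^2d\nu$. We also
use $\varphi(-\zeta)\le1/(e^\zeta-1)$. It remains to choose the parameters.

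\paragraph{The range $b\le144$.}
Take $a=e^{-2\gamma r^2}$ and $\beta=b-(L-1)/3$, so that $\theta=1+b$. Since
$(1-a)^2=(1-a^2)\tanh(\gamma r^2)\le(1-a^2)\gamma r^2$,
Proposition~\ref{prop:thin} gives \eqref{eq:mgf} provided that
\begin{equation}\label{eq:goal}
\max\{\kappa(\beta),\gamma/\beta\}+2\varphi(-\zeta)\le1/b.
\end{equation}
Condition \eqref{eq:shrink} holds for $(\lambda,\Lambda)=(8\gamma,8\gamma)$ and for
$(\lambda,\Lambda)=(16\gamma,20\gamma)$. Indeed, with $p=4\gamma r^2$, the first
follows from $2pe^{-p}\le2p/(1+p)\le\log(1+2p)$. The second is the inequality
$4pe^{-p}\le\log(1+5p)$, which follows from
\[
\frac{5p}{\log(1+5p)}\le\frac23\sqrt{1+5p}+\frac{2+5p}6
\le\frac{49}{45}+\frac{11}6p\le\frac54e^p .
\]
The first step is Carlson's bound on the logarithmic mean \cite{Car}. The second
uses $\sqrt y\le\frac3{10}y+\frac56$. The third holds because
$\min_p(\frac54e^p-\frac{11}6p)=\frac{11}6(1-\log\frac{22}{15})>1.13$.

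For $b\le1/2$, take $L=1+b$, $\gamma=1/2$ and $\lambda=\Lambda=4$. Then
$\beta=2b/3$, $\zeta=4b$, $b\gamma/\beta=3/4$, and
\[
b\kappa(\beta)=b\log(1+1/b)+\frac b{2(1+b)}\le\frac{\log3}2+\frac16<\frac34 .
\]
Put $y=e^{-\zeta}$. Applying $\log(1/y)\le(1-y)/\sqrt y$ to both $y$ and $1-y$
gives $\zeta\varphi(-\zeta)\le\sqrt{y(1-y)}\le1/2$. Thus
$2\varphi(-\zeta)\le1/(4b)$, and \eqref{eq:goal} follows.

For $1/2\le b\le144$, take $(\lambda,\Lambda)=(16\gamma,20\gamma)$ and the values
of $L,\gamma$ in the following table.
\[
\begin{array}{c|cccc|cccc}
[b_0,b_1]&L&\gamma&\zeta&s&1/\kappa(\beta)&\beta/\gamma&e^\zeta-1&2b_1(b_1+s)/s\\\hline
{[1/2,1]}&7/4&2/5&3.2&0.1&>0.601&0.625&>23&22\\
{[1,7]}&2&5/8&7.5&0.06&>1.0602&>1.066&>1807&<1648\\
{[7,144]}&11/5&15/16&14.25&0.035&>7.037&7.04&>1.5\cdot10^6&<1.2\cdot10^6
\end{array}
\]
The columns $1/\kappa(\beta)$ and $\beta/\gamma$ are evaluated at $b=b_0$, where
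both exceed $b_0+s$. Both have derivative at least one in $b$, so the maximum in
\eqref{eq:goal} is at most $1/(b+s)$ on $[b_0,b_1]$. The last two columns give
$2\varphi(-\zeta)\le s/(b(b+s))$ there. This proves \eqref{eq:goal}.

\paragraph{The range $b\ge144$.}
Let $\rho=1/(3\sqrt b)$. Apply the procedure separately to the points with
$r^2\le\rho$ and to those with $r^2>\rho$, and add the results. Denote the two
restrictions of $\nu$ by $\nu_1,\nu_2$. The errors $e_j=S_j-\int x\,d\nu_j$ are
independent.

For $\nu_1$, take $a=1$, $\lambda=(\log2)/\rho$, $\Lambda=1/\rho$, $L=2$ and
$\beta_1=b-1/3$. Then \eqref{eq:shrink} holds by convexity, $\theta=1+b$, and
$\zeta\ge1.15\sqrt b$. The last row of the table gives
$1/\kappa(\beta)\ge\beta+0.437$ for $\beta\ge6.6$, so
$\kappa(\beta_1)\le1/(b+0.1)$. Also $e^{1.15\sqrt b}-1\ge20b(b+0.1)$ for $b\ge144$.
Proposition~\ref{prop:thin} with $h=e_2$ therefore yields
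\begin{equation}\label{eq:light}
2\log\E\Bigl[\exp\Bigl(\frac{\norm{e_1+e_2}^2}{2(1+b)}\Bigr)\Bigm|e_2\Bigr]
\le\frac{\norm{e_2}^2}{\beta_1}+\frac1b\int r^2d\nu_1 .
\end{equation}
For $\nu_2$, take $a=1/(1+r^2)$, $\lambda=\Lambda=4$, $L=1+\sqrt b/4$ and
$\beta_2=b-4/3-\sqrt b/12$. Then $\theta=\beta_1$ and $\zeta=\sqrt b$. Condition
\eqref{eq:shrink} holds because $4a^2r^2\le4r^2/(1+2r^2)\le\log(1+4r^2)$. For
$r^2>\rho$ and $b\ge144$ we have
\[
(1-a)^2+a^2r^2=\frac{r^2}{1+r^2}\le\frac{r^2}{1+\rho},\qquad
(1+\rho)\beta_2\ge b+1,\qquad e^{\sqrt b}-1\ge2b(b+1).
\]
Proposition~\ref{prop:thin}, with $h$ equal to the bias, gives
$2\log\E\exp(\norm{e_2}^2/(2\beta_1))\le b^{-1}\int r^2d\nu_2$. Together with
\eqref{eq:light}, this proves \eqref{eq:mgf}.

\paragraph{Return to a fixed sample size.}
Let $\epsilon=(K/n)^{1/3}$, and compute the pilot $\mu_0$ from the first
$\lceil\epsilon n\rceil$ samples. By Lemma~\ref{lem:pilot}, outside an event of
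probability $e^{-K}$,
\[
\norm{\mu_0-\ms}^2\le\Delta^2:=C\,\frac{T+VK}{\epsilon n}
=\frac{C\epsilon^2(T+VK)}K .
\]
Draw an independent Poisson variable $N$ with mean $n_1=(1-4\epsilon)n$. It
exceeds the number of unused samples with probability at most
$e^{-2\epsilon^2n}\le e^{-K}$, and in that case we output $\mu_0$. For the analysis,
extend the sample to an infinite sequence.

Put $V'=V+\Delta^2$. Given a successful pilot, the next $N$ vectors
$(X_i-\mu_0)/\sqrt{n_1V'}$ form a Poisson process satisfying \eqref{eq:nu}, with
$D=(T+\Delta^2)/V'$ and $m=\sqrt{n_1/V'}\,(\ms-\mu_0)$. Set
$\tilde\mu=\mu_0+\sqrt{V'/n_1}\,S$. By \eqref{eq:poisson}, with probability at least
$1-3e^{-K}=1-\delta$,
\[
\norm{\tilde\mu-\ms}\le\frac{\sqrt{T+\Delta^2}+\sqrt{2K(V+\Delta^2)}}{\sqrt{n_1}}
\le(1+C\epsilon)\frac{\sqrt T+\sqrt{2VK}}{\sqrt n}.
\]
This completes the proof.\qed

\subsection{Proof of Theorem \ref{thm:lower}}
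Let $N=\lfloor99\log(1/\delta)\rfloor$. For a sign $s$, let $Z$ take the values
$s,-s,0$ with probabilities $1.1N/n$, $0.9N/n$, $1-2N/n$. Let $U$ be independent of
$Z$ and uniform on $\{1,\dotsc,N^2\}$, and put $\omega=(Z,U)$. Index the
coordinates of $\ell_\infty^d$ by the sets $A\subset\{\pm1\}\times\{1,\dotsc,N^2\}$
having at most $N$ elements of each sign. Given signs $\xi=(\xi_A)_A$, define
\[
X^A=2Z+\xi_A|Z|\,\mathbf 1\{\omega\notin A\}.
\]
Since $n\P(\omega\in A)\le2$, we have
\begin{equation}\label{eq:means}
\bigl|n\E X^A-0.4Ns-2N\xi_A\bigr|\le2,\qquad
n\var X^A\le9(1.1N)+0.9N+8=:n\bar\sigma^2 .
\end{equation}
The norm of $\sum_i(X_i-\ms)$ is at most
\[
2\Bigl|\sum_i(Z_i-\E Z)\Bigr|+\Bigl|\sum_i(|Z_i|-\E|Z|)\Bigr|
+\max_A\#\{i:\omega_i\in A\}+2.
\]
The first two terms have expectation $O(\sqrt N)$. The maximum is at most
$N+\#\{i:Z_i=-s\}$ plus the number of pairs $i<j$ with $\omega_i=\omega_j$ and
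$Z_i=s$. The expected number of such pairs is at most one. We can thus take
$n\bar R=1.9N+C\sqrt N$. For large $N$,
\begin{equation}\label{eq:gap}
1.01\,n\Bigl(\bar R+\bar\sigma\sqrt{\tfrac{2\log(1/\delta)}n}\Bigr)
=1.01\Bigl(1.9+\sqrt{\tfrac{21.6}{99}}+o(1)\Bigr)N<2.395N .
\end{equation}

Choose $s$ and all the $\xi_A$ independently and uniformly. Let $\mathcal E$ be the
event that exactly $N$ of the $Z_i$ equal $1$ and exactly $N$ equal $-1$. Then
\[
\P(\mathcal E)=\P\bigl(\mathrm{Bin}(n,2N/n)=2N\bigr)\binom{2N}N(0.55\cdot0.45)^N
\ge\frac{0.99^N}{CN}>4\delta
\]
for small $\delta$, because $99\log(1/0.99)<1$. On $\mathcal E$, the likelihood of
$(\omega_i)_i$ does not depend on $s$. Moreover, the set
$A^*=\{\omega_i:Z_i\ne0\}$ indexes a coordinate, and $X_i^{A^*}=2Z_i$ for every
$i$, whatever the value of $\xi_{A^*}$. Hence $(s,\xi_{A^*})$ is uniform on
$\{\pm1\}^2$ given the sample and $(\omega_i)_i$.

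By \eqref{eq:means}, the values $(1,1)$ and $(-1,-1)$ give means whose
$A^*$-coordinates differ by at least $(4.8N-4)/n$. With conditional probability at
least $1/4$, the error is therefore at least $(2.4N-2)/n$. In view of
\eqref{eq:gap}, the failure probability averaged over $(s,\xi)$ exceeds $\delta$,
so it exceeds $\delta$ for some $(s,\xi)$.\qed

\subsection{Proof of Proposition \ref{prop:wills}}
Let $\mathbb Q$ have density $e^W/\E e^W$ with respect to $\mathcal P^n$. Let $Q_i$
be the conditional law of $X_i$ given $X_1,\dotsc,X_{i-1}$ under $\mathbb Q$.
Changing one sample changes $W$ by at most $2b$, so $Q_i\le B\mathcal P$ with
$B=e^{2b}$. The chain rule for relative entropy, together with the variational
inequality $\int f\,dQ_i\le\log\E e^{f(X)}+\KL(Q_i\|\mathcal P)$, gives
\begin{equation}\label{eq:chain}
\log\E e^W=\E_{\mathbb Q}\Bigl[W-\sum_i\KL(Q_i\|\mathcal P)\Bigr]
\le\E_{\mathbb Q}\sup_f\sum_i\int f\,d(\delta_{X_i}-Q_i).
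\end{equation}
Let $\Psi$ be a supremum of affine functionals of a signed measure, or an average
of such suprema, and put
\[
g_s(x)=\tfrac12\Psi(s\delta_x)+\tfrac12\Psi(-s\delta_x)-\Psi(0).
\]
Convexity gives $0\le Bg_2\le g_{2B}$. If $Q\le B\mathcal P$ and $Y,Y'$ are
independent with law $Q$, then
\[
\E\Psi(\delta_Y-Q)\le\E\Psi(\delta_Y-\delta_{Y'})\le\Psi(0)+\int g_2\,dQ
\le\Psi(0)+\int g_{2B}\,d\mathcal P=\E\Psi(2B\varepsilon\delta_X).
\]
Apply this conditionally on $X_1,\dotsc,X_{i-1}$, for $i=n,n-1,\dotsc,1$. Each step
replaces $\delta_{X_i}-Q_i$ in \eqref{eq:chain} by $2B\varepsilon_i\delta_{X_i'}$,
with a fresh sign and a fresh $X_i'\sim\mathcal P$, and does not decrease the
expectation. The final expression is the asserted bound.\qed

\subsection{Proof of Proposition \ref{prop:thin}}
Let $\tilde\nu$ be the image of $\nu$ under $x\mapsto ax$. Put
$\Sigma=\int y\otimes y\,d\tilde\nu\preceq I$, $D_\nu=\int r^2d\nu$,
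$\beta'=\beta+2/3$ and $\epsilon=1/(6\beta')$.

\paragraph{The accepted points have a bounded density.}
Fix $t$, and define
\[
U=\lambda A_t-(\zeta+\Lambda t)I,\qquad M_t=\varphi'(U)=e^U(I-e^U)^{-1},\qquad
c_t=\varphi'(-\zeta-\Lambda t).
\]
The acceptance rule maintains $U\prec0$. In particular $A_1\preceq LI$. Also
$M_t-c_tI$ is positive semidefinite and of finite rank.

Write $e^{\lambda y\otimes y}=I+\alpha(y)\,y\otimes y$, where
$\alpha(y)=(e^{\lambda\norm y^2}-1)/\norm y^2$. We use the generalized
Golden--Thompson inequality \cite{HP}: for symmetric matrices $U,U'$ and integers
$j\ge1$,
\[
\tr e^{j(U+U')}\le\tr\bigl(e^{U/2}e^{U'}e^{U/2}\bigr)^j .
\]
Apply it with $U'=\lambda y\otimes y$ on the span of $y$ and the range of $A_t$,
divide by $j$, and sum over $j$. If $\alpha(y)\langle y,M_ty\rangle<1$, the series
converges, and the rank-one determinant formula gives
\[
\Phi_t(A_t+y\otimes y)-\Phi_t(A_t)\le-\log\bigl(1-\alpha(y)\langle y,M_ty\rangle\bigr).
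\]
In all cases, therefore,
$1-p_t(y)\le\alpha(y)\langle y,M_ty\rangle+\epsilon\norm y^2$. By \eqref{eq:shrink},
the operator $\int\alpha(y)\,y\otimes y\,d\tilde\nu$ has norm at most $\Lambda$ and
trace at most $\Lambda D_\nu$. Consequently
\begin{align*}
\int(1-p_t)\,d\tilde\nu&\le\Lambda\tr(M_t-c_tI)+\Lambda c_tD_\nu+\epsilon\tr\Sigma\\
&=-(\partial_t\Phi_t)(A_t)+\Lambda c_tD_\nu+\epsilon\tr\Sigma .
\end{align*}
The accepted pairs $(t_i,y_i)$ have predictable intensity
$p_t(y)\,dt\,\tilde\nu(dy)$ in their own filtration. Their log-density with respect
to the Poisson process of intensity $dt\,\tilde\nu(dy)$ is thus
\[
\sum_i\log p_{t_i}(y_i)+\int_0^1\!\!\int(1-p_t)\,d\tilde\nu\,dt .
\]
The jumps and the drift of $\Phi_t(A_t)$ add up to $\Phi_1(A_1)\ge0$, and
$\int_0^1\Lambda c_t\,dt\le\varphi(-\zeta)$. By \eqref{eq:accept}, the density is
at most
\begin{equation}\label{eq:density}
\mathbf 1\{A_1\preceq LI\}\,
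\exp\bigl(-\epsilon\tr A_1+\epsilon\tr\Sigma+D_\nu\varphi(-\zeta)\bigr).
\end{equation}

\paragraph{A self-normalized bound.}
For a Poisson process with intensity $\tilde\nu$, let $z=\sum_iy_i-m_a+h$ and
$A=\sum_iy_i\otimes y_i$. Delyon's inequality $e^{u-u^2/6}\le1+u+u^2/3$, valid for
all real $u$ \cite{Del}, and the exponential formula for Poisson processes give
\[
\E\exp\bigl(\langle g,z\rangle-\tfrac16\langle g,Ag\rangle\bigr)
\le\exp\bigl(\langle g,h\rangle+\tfrac13\langle g,\Sigma g\rangle\bigr)
\qquad(g\in\mathbb B).
\]
In finite dimension, average over $g\sim N(0,I/\beta')$ to get
\[
\E\,\frac{\exp\bigl(\frac12\langle z,(\beta'I+A/3)^{-1}z\rangle\bigr)}
{\det(I+A/(3\beta'))^{1/2}}
\le\frac{\exp\bigl(\frac12\langle h,(\beta'I-2\Sigma/3)^{-1}h\rangle\bigr)}
{\det(I-2\Sigma/(3\beta'))^{1/2}} .
\]
Now $\theta=\beta'+L/3$ and $\det(I+A/(3\beta'))^{1/2}\le e^{\epsilon\tr A}$. By
convexity, $-\log(1-2u/(3\beta'))\le u\log(\beta'/\beta)$ for $u\in[0,1]$. Hence
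\[
\E\Bigl[\mathbf 1\{A\preceq LI\}
\exp\Bigl(\frac{\norm z^2}{2\theta}-\epsilon\tr A\Bigr)\Bigr]
\le\exp\Bigl(\frac{\norm h^2}{2\beta}+\frac{\tr\Sigma}2\log\frac{\beta'}\beta\Bigr).
\]
This extends to infinite dimension by taking increasing finite-rank projections
and using monotone convergence. Combine it with \eqref{eq:density}, and note that
$\log(\beta'/\beta)+2\epsilon=\kappa(\beta)$.\qed

\subsection{Proof of Lemma \ref{lem:pilot}}
Let $m=\lfloor n/k\rfloor$, so that $km\ge n/2$. Fix
$r>4\sigma/\sqrt m+128C_n/\sqrt n$. Let $\chi$ equal $0$ on $(-\infty,r]$ and $1$ on
$[2r,\infty)$, and be linear in between. For the clean blocks put
$W=\sup_{\norm u_*\le1}\sum_j\chi(u(Y_j-\ms))$. Chebyshev's inequality,
symmetrization and contraction give
\[
\E W\le\frac{k\sigma^2}{mr^2}+\frac2r\,\E\Bigl\lVert\sum_j\varepsilon_j(Y_j-\ms)\Bigr\rVert
\le\frac k{16}+\frac{4\sqrt n\,C_n}{rm}\le\frac k8 .
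\]
By the bounded differences inequality, $W\le3k/8$ with probability at least
$1-e^{-k/8}\ge1-e^{-K}$. At most $K\le k/16$ blocks are altered, and
$3k/8+k/16<k/2$. The function \eqref{eq:pilot} is therefore at most $2r$ at $\ms$,
and at most $4r$ at $\mu_0$. Hence $\norm{\mu_0-\ms}\le6r$.\qed

\subsection{Proof of Lemma \ref{lem:scalar}}
\paragraph{The case $G\ge400$.}
Take $a=4$, $A=4.8$, $B=0$, $c=0.2$ and $d=-\log6$. Then \eqref{eq:budget} reads
$8+\log6\le4\sqrt6$, which holds as $8+\log6<9.792$ and $4\sqrt6>9.797$. For any
$H\ge4$ we have $F\ge1/6$ and $cq(\sqrt Gz)\ge\min\{80z^2,16|z|\}$. If $|z|\le1/5$,
then $4z-80z^2\le\log(1+4z)\le\log F$. If $|z|\ge1/5$, then
$4z-16|z|\le-\log6\le\log F$. The left-hand side of \eqref{eq:scalar} is a convex
combination of $4z-cq(\sqrt Gz)$ and $d$, and both are at most $\min\{\log F,1\}$.
This proves \eqref{eq:scalar}.

From now on, $e^{-4}\le G<400$. Define
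\[
m(g)=\frac{(g-1)^2}{\psi(g)}=\Bigl(\int_0^1\frac{u\,du}{1-u+ug}\Bigr)^{-1}.
\]

\paragraph{An entropy inequality.}
We claim that there are $\vartheta\in[3/4,1]$, $B\in[0,1/G]$ and
$k\in[-1,6G/m(G)]$ such that, with $d=3+BG-\vartheta k$,
\begin{equation}\label{eq:entropy}
\vartheta w\,\psi(h/w)+d(1-w)\le\psi(h)+Bh\,\frac{1-w}w
\qquad(h>0,\ 0<w\le1).
\end{equation}
This is clear for $w=1$. Otherwise write $h=e^x$ and $w=e^{-\ell}$, and let
$\rho(\ell)=1-\ell/(e^\ell-1)$. The function $\rho$ is concave, with
$\rho(0+)=0$ and $0\le\rho'\le1/2$. Direct calculation gives
\begin{equation}\label{eq:identity}
\frac{w\,\psi(h/w)}{1-w}=\frac{\psi(h)}{1-w}+x+\rho(\ell).
\end{equation}
It therefore suffices to show that $\Theta\ge d$, where
\[
\Theta(x,\ell)=(1-\vartheta)Q(x,\ell)+Be^{x+\ell}-\vartheta(x+\rho(\ell)),\qquad
Q(x,\ell)=\frac{\psi(e^{\max\{x,0\}})}{1-e^{-\ell}} .
\]

If $G\le1$, take $\vartheta=1$, $B=1/G$ and $k=3+\log G$. Then
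$\Theta\ge1-\log G+\ell-\rho(\ell)\ge d$. The condition $k\le6G/m(G)$ amounts to
\[
\log G-\frac{3(G^2-1)}{G^2+4G+1}\le0 .
\]
This holds because the left-hand side vanishes at $1$ and has derivative
$(G-1)^4/(G(G^2+4G+1)^2)\ge0$.

If $G>1$, continuity provides $h_0>1$ and $w_0\in(0,1)$ with
\[
h_0/w_0=G,\qquad\psi(h_0)=3(1-w_0).
\]
At the corresponding point $(x_0,\ell_0)$ we have $Q=3$,
$Q_x=(h_0-1)/(1-w_0)\ge3$ and $Q_\ell\le0$. Define $\vartheta$ and $B$ by
\[
\frac\vartheta{1-\vartheta}=\frac{Q_x-Q_\ell}{1-\rho'(\ell_0)},\qquad
BG=\vartheta-(1-\vartheta)Q_x=\vartheta\rho'(\ell_0)-(1-\vartheta)Q_\ell .
\]
Then $\vartheta\in[3/4,1)$, $BG\in[0,1]$, and $(x_0,\ell_0)$ is a critical point of
$\Theta$.

The function $\Theta$ is convex. Indeed, for $x\ge0$,
$\sqrt{\psi(e^x)}=x(\int_0^1(1-u)e^{ux}du)^{1/2}$ is a product of nonnegative
increasing convex functions, since the integral is log-convex. Thus $Q$ is the
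square of a nonnegative convex function divided by a positive concave one, and so
is convex. With $k=w_0\psi(G)/(1-w_0)$, identity \eqref{eq:identity} now gives
$\min\Theta=3+BG-\vartheta k=d$.

The condition $k\le6G/m(G)$ is $(h_0-w_0)^2\le6h_0(1-w_0)$, or equivalently
$\sqrt{1-w_0}\ge\sqrt{3h_0/2}-\sqrt{1+h_0/2}$. Since $\psi(h_0)=3(1-w_0)$, it
follows from
\[
\psi(h)\ge6h+3-3\sqrt{3h(h+2)}\qquad(h\ge1).
\]
Both sides vanish at $h=1$, and the comparison of their derivatives reduces to
\[
27h(h+1)^2-(5h+1)^2(h+2)=2(h-1)^3\ge0 .
\]
This proves the claim.

\paragraph{Dualization.}
Up to a constant factor, $m$ is a harmonic mean of positive affine functions, and
is therefore concave. Write its tangent at $G$ as $4(m_0+m_1g)$. Differentiation
gives
\[
4m_0=m(G)^2\int_0^1\frac{u(1-u)\,du}{(1-u+uG)^2}>0,\qquad
4m_1=m(G)^2\int_0^1\frac{u^2\,du}{(1-u+uG)^2}>0 .
\]
For all $g>0$ and all real $\xi$,
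\begin{equation}\label{eq:quad}
\psi(g)\ge\frac{(g-1)^2}{4(m_0+m_1g)}\ge(1-g)\xi-(m_0+m_1g)\xi^2 .
\end{equation}
Set $\alpha=2\sqrt6\,G/m(G)$ and
\[
a=\vartheta\alpha,\qquad A=\vartheta m_1\alpha^2,\qquad c=\vartheta m_0\alpha^2/G.
\]
Then $A+c=6\vartheta G/m(G)$ and $3+BG-d=\vartheta k\le6\vartheta G/m(G)$. Adding
these gives \eqref{eq:budget}. Next substitute \eqref{eq:quad} into
\eqref{eq:entropy}, with $g=h/w$, $\xi=\alpha z$ and $w=1/(1+t)$:
\[
\frac{az-cGz^2+dt}{1+t}\le h(1+az+Az^2+Bt)-1-\log h\qquad\text{for all }h>0 .
\]
It follows that $1+az+Az^2+Bt>0$. Minimizing over $h$ bounds the left-hand side by
$\log(1+az+Az^2+Bt)$.

\paragraph{Truncation.}
As $G$ ranges over $[e^{-4},400)$, the numbers $a,A,c$ stay in a compact subset of
$(0,\infty)$, while $B\le e^4$ and $d\le5$. For $|z|\le H/20$ we have $q(z)=z^2$ and
$q(\sqrt Gz)=Gz^2$, so the left-hand side of \eqref{eq:scalar} is at most $\log F$.
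For $|z|>H/20$ we have $q(z)\ge H|z|/20$ and $q(\sqrt Gz)\ge GH|z|/20$. If $H$ is a
large enough absolute constant, then for such $z$
\[
az-cq(\sqrt Gz)\le0\le az+Aq(z),
\]
and the same bound follows from the case $z=0$. Finally, these two cases show that
the left-hand side of \eqref{eq:scalar} is uniformly bounded above, and that
\[
F\ge\min_{|z|\le H/20}e^{az-cGz^2},
\]
which is uniformly bounded away from zero. A sufficiently large $M$ completes the
proof.\qed

\begin{thebibliography}{99}\small
\bibitem{ACH} I.~Aden-Ali, Y.~Cherapanamjeri, M.~M.~H{\o}gsgaard, K.~G.~Larsen and
N.~Zhivotovskiy. Phase transitions in heavy-tailed mean estimation under $\ell_p$
norms. arXiv:2611.20176, 2026.
\bibitem{Bah} S.~Bahmani. Nearly optimal robust mean estimation via empirical
characteristic function. arXiv preprint, 2020; \emph{Bernoulli} 27, 2021.
\bibitem{BM} D.~Bartl and S.~Mendelson. Uniform mean estimation via generic
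chaining. arXiv:2502.15116, 2025.
\bibitem{BSS} J.~Batson, D.~Spielman and N.~Srivastava. Twice-Ramanujan
sparsifiers. \emph{SIAM J. Comput.} 41, 2012.
\bibitem{Car} B.~C.~Carlson. The logarithmic mean. \emph{Amer. Math. Monthly} 79,
1972.
\bibitem{Cat} O.~Catoni. Challenging the empirical mean and empirical variance: a
deviation study. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 48, 2012.
\bibitem{CG} O.~Catoni and I.~Giulini. Dimension-free PAC-Bayesian bounds for
matrices, vectors, and linear least squares regression. arXiv:1712.02747, 2017.
\bibitem{PLS} V.~H.~de la Pe\~na, T.~L.~Lai and Q.-M.~Shao. \emph{Self-Normalized
Processes}. Springer, 2009.
\bibitem{Del} B.~Delyon. Exponential inequalities for sums of weakly dependent
variables. \emph{Electron. J. Probab.} 14, 2009.
\bibitem{DL} J.~Depersin and G.~Lecu\'e. Optimal robust mean and location estimation
via convex programs with respect to any pseudo-norms. \emph{Probab. Theory Related
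Fields} 183, 2022.
\bibitem{GM} P.~Gr\"unwald and N.~Mehta. A tight excess risk bound via a unified
PAC-Bayesian--Rademacher--Shtarkov--MDL complexity. \emph{ALT}, 2019.
\bibitem{GHP} S.~Gupta, S.~B.~Hopkins and E.~Price. Beyond Catoni: sharper rates for
heavy-tailed and robust mean estimation. \emph{COLT}, 2024.
\bibitem{HP} F.~Hiai and D.~Petz. The Golden--Thompson trace inequality is
complemented. \emph{Linear Algebra Appl.} 181, 1993.
\bibitem{LT} M.~Ledoux and M.~Talagrand. \emph{Probability in Banach Spaces}.
Springer, 1991.
\bibitem{LMVW} Lee, Mathashery, Valiant and Wang. Optimal sub-Gaussian mean
estimation in low dimensions. Public draft, November 2026; cited after \cite{Rub}.
\bibitem{LV1} J.~C.~H.~Lee and P.~Valiant. Optimal sub-Gaussian mean estimation in
$\mathbb R$. \emph{FOCS}, 2021.
\bibitem{LV2} J.~C.~H.~Lee and P.~Valiant. Optimal sub-Gaussian mean estimation in
very high dimensions. \emph{ITCS}, 2022.
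\bibitem{LM} G.~Lugosi and S.~Mendelson. Near-optimal mean estimators with respect
to general norms. \emph{Probab. Theory Related Fields} 175, 2019.
\bibitem{Rub} B.~Rubtsov. Unknown-scale sharp mean estimation under finite
covariance. arXiv:2612.09049, 2026.
\bibitem{Vit} R.~A.~Vitale. The Wills functional and Gaussian processes.
\emph{Ann. Probab.} 24, 1996.
\end{thebibliography}
\end{document}
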